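\documentclass[11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\height}{ht}
\def\O{\mathcal O}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\q{\mathfrak q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Rational singularities and equations of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete intersection has rational singularities, in any
characteristic, if the codimension of its singular locus in the ambient space
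exceeds the sum of the degrees of its equations. The bound is sharp, and no
hypothesis on the Frobenius map is needed. We obtain Grauert--Riemenschneider
vanishing for forms of large strength and for canonical quartic hypersurfaces of
any dimension, as well as new cases of Lipman's vanishing conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Rings and schemes in this paper are Noetherian, and schemes are separated. A
\emph{variety} is an integral scheme of finite type over a field. A
\emph{resolution} is a projective birational morphism whose source is regular
and integral. Our theorems concern every resolution of a given scheme; we make no
claim about the existence of one.

In characteristic zero, the vanishing theorem of Grauert and Riemenschneider
underlies most criteria for rational singularities, including Elkik's theorem
that canonical singularities are rational, \cite{El}. In characteristic $p$ this
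vanishing fails, \cite{HK}, and even terminal singularities need not be
Cohen--Macaulay, \cite{To}. The usual substitutes control only the top
cohomology: F--rational rings are pseudo-rational by \cite{Sm}, and so are the
complete intersections that satisfy the jet scheme criterion of \cite{IR}. For
the intermediate direct images $R^i\pi_*\O_Y$ of a resolution $\pi:Y\to X$, much
less is known. Chatzistamatiou and R\"ulling proved that they vanish when $X$ is
regular, \cite{CR1, CR2}. Baudin, Kawakami, and R\"osler asked whether
Grauert--Riemenschneider vanishing holds for Cohen--Macaulay klt singularities,
and proved that it does in dimension three, \cite{BKR}. In higher dimensions they
obtained a Witt vector statement which ignores $p$--torsion.

Over the complex numbers there is a simple numerical test: a hypersurface of
degree $d$ has rational singularities if its singular locus has codimension
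greater than $d$ in the ambient space. Bounds of this kind come from vanishing
theorems and from estimates for log canonical thresholds, see \cite{dFEM}. They
are closely related to the theorem of Kazhdan and Ziegler that polynomials of
large strength define rational singularities in characteristic zero, \cite{KZ}.
We settle the question of whether this test is valid in characteristic $p$. For a
complete intersection of polynomials of degrees $d_1,\dots,d_c$, we show that
every component of the non-rational locus has codimension at most
$d_1+\dots+d_c$ in the ambient space (Corollary \ref{codim}). This comes from a
local statement, Theorem \ref{main}, in which the variables may carry weights and
the coefficients may lie in any ring. In particular, it holds in mixed
characteristic. The singularities in question are often not F--pure, so they
cannot be treated by Frobenius splitting.

It follows that the regular sequences of large strength studied by Ananyan and
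Hochster, \cite{AH}, define rational singularities in all characteristics.
Combining our bound with \cite{BKR}, we answer the question of that paper for
cubic and quartic hypersurfaces of every dimension, and for varieties of
codimension three defined by quadrics. We also prove Lipman's vanishing
conjecture, \cite{Li}, for ideals generated by polynomials of degree less than
the height of the ideal. The conjecture is false in general, by a recent example
of Ishizuka and Yoshikawa, \cite{IY}. We do not decide whether an arbitrary
strongly F--regular singularity is rational. For that problem we obtain only a
bound, in terms of the defining equations, on the codimension in which a failure
would first appear (Corollary \ref{frat}).

The proof joins the generic point of $X$ to the hyperplane at infinity by
polynomial curves, whose existence goes back to Tsen and Lang, \cite{La}. Such
curves are classically used to decompose a multiple of the diagonal, as in
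\cite{BEL}. That does not suffice here, since the multiple may be divisible by
$p$. Instead we compute the Hilbert series of the graded ring of polynomial
curves modulo $p$, and find a family of curves whose base has Euler
characteristic prime to $p$. The use of Euler characteristics in place of degrees
of zero-cycles is taken from \cite{ELW, Wi}. The principle that vertical
correspondences act trivially on the cohomology of the structure sheaf is due to
\cite{CR1}. We prove a version for coherent sheaves, removing torsion by
flattening in the manner of \cite{KS}.

\section{Preliminaries}

A \emph{modification} is a proper birational morphism of integral schemes. The
residue field of a point $s$ is denoted $\kappa(s)$. For a coherent sheaf on a
proper scheme over a field $L$, the Euler characteristic $\chi$ is computed using
dimensions over $L$.

\begin{defn}
For a resolution $\pi:Y\to X$, let $N(\pi)$ be the support of the cone of
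$\O_X\to R\pi_*\O_Y$. We call this closed subset of $X$ the \emph{non-rational
locus}. We say that $X$ has \emph{rational singularities} if it is
Cohen--Macaulay and $N(\pi)$ is empty for every resolution $\pi$.
\end{defn}

The following known facts will be used only in the applications.

\begin{thm}\label{known}
Let $\pi:Y\to X$ be a resolution of an excellent integral scheme with a dualizing
complex.
\begin{enumerate}
\item The set $N(\pi)$ is contained in the singular locus of $X$.
\item If $X$ is Cohen--Macaulay and $N(\pi)$ is empty, then
$R\pi_*\omega_Y\cong\omega_X$.
\item If $X$ is Cohen--Macaulay and $\pi_*\omega_Y=\omega_X$, then the map
$\O_X\to R\pi_*\O_Y$ splits. These hypotheses hold if $X$ is F--rational.
\item If $X$ is Cohen--Macaulay and of klt type, then $\pi_*\omega_Y=\omega_X$,
and $N(\pi)$ has codimension at least four in $X$.
\end{enumerate}
\end{thm}

\begin{proof}
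Part (1) is \cite[Theorem 1.1]{CR2}, and (2) is Grothendieck duality. For (3),
dualize the composition $\pi_*\omega_Y\to R\pi_*\omega_Y\to\omega_X$, which is an
isomorphism; the assertion about F--rational rings is in \cite{Sm}. Part (4) is
proved in \cite{BKR}; the bound on the codimension is the result for dimension at
most three, applied to the local rings of $X$.
\end{proof}

We shall need traces of cohomology classes. Let $g:\Gamma\to S$ be a proper
morphism, and fix $\beta\in H^i(\Gamma,\O_\Gamma)$, viewed as a morphism
$\O_\Gamma\to\O_\Gamma[i]$ in the derived category. Let $\F$ be a coherent sheaf
on $\Gamma$ of finite Tor-dimension over $S$. Then $Rg_*\F$ is a perfect complex,
and $\beta$ induces a morphism $Rg_*\F\to Rg_*\F[i]$. We denote its trace by
$$
t(\F)\in H^i(S,\O_S).
$$
After a change of base, $t$ is always formed using the pullback of $\beta$.

\begin{lem}\label{trace}
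With this notation, the following hold.
\begin{enumerate}
\item The function $t$ is additive on short exact sequences of coherent sheaves
of finite Tor-dimension over $S$.
\item Let $h:S'\to S$ be a morphism with $\Tor_j^S(\F,\O_{S'})=0$ for $j>0$, and
let $\F'$ be the pullback of $\F$ to $\Gamma\times_SS'$. Then $t(\F')=h^*t(\F)$.
\item If $s$ is a section of $g$, then $t(s_*\O_S)=s^*\beta$.
\item If $S$ is integral with generic point $\eta$, and $\beta=g^*\alpha$, then
$t(\F)=\chi(\F_\eta)\,\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Tensoring $\beta$ with a filtered sheaf and applying $Rg_*$ gives a morphism in
the filtered derived category. Hence (1) follows from the additivity of traces in
that category, \cite[V.3.7.7]{Il}. In (2), a \v Cech complex shows that the base
change map $Lh^*Rg_*\F\to Rg'_*\F'$ is an isomorphism. It commutes with $\beta$,
and traces commute with pullback. Part (3) is immediate. In (4), the projection
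formula identifies the endomorphism with $\mathrm{id}\otimes\alpha$, and the
perfect complex $Rg_*\F$ has rank $\chi(\F_\eta)$.
\end{proof}

\begin{cor}\label{inject}
Let $g:S\to Y$ be a proper morphism, where $Y$ is regular, integral, and of finite
dimension. If $\chi(\O_{S_\eta})$ is a unit on $Y$, then
$g^*:H^i(Y,\O_Y)\to H^i(S,\O_S)$ is injective for all $i$.
\end{cor}

\begin{proof}
Since $Y$ is regular, $\O_S$ has finite Tor-dimension over $Y$. If
$g^*\alpha=0$, then $\chi(\O_{S_\eta})\,\alpha=0$ by Lemma \ref{trace} (4).
\end{proof}

Polynomials in $\mathbb Q[z]$ are ordered by their values for $z\gg0$. For a
coherent sheaf $\F$ on $\P^r_S$, the fibers $\F_s$ have only finitely many Hilbert
polynomials. For each of these, say $P$, there is a locally closed subscheme
$S_P\subseteq S$ such that a morphism to $S$ factors through $S_P$ precisely when
the pullback of $\F$ is flat with Hilbert polynomial $P$. If $P$ is the largest
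polynomial that occurs, then $S_P$ is closed. For all this see
\cite[Theorem 5.13]{Ni}.

\begin{lem}\label{wellorder}
Fix $r$, $b$, and $e$. The Hilbert polynomials of quotients of
$\O(-b)^{\oplus e}$ on $\P^r$, over all fields, form a well-ordered set.
\end{lem}

\begin{proof}
Passing to initial submodules, each such polynomial is determined by an
$e$--tuple of monomial ideals. Antichains of monomial ideals are finite by
\cite{Mac}, and ascending chains stabilize. Hence in any infinite sequence of
$e$--tuples, some term contains a later term componentwise. The corresponding
sequence of Hilbert polynomials is then not strictly decreasing.
\end{proof}

\section{Families of rational curves}

In this section we show that a class in the cohomology of the structure sheaf is
constant along a family of rational curves, once the base has been modified. No
regularity is assumed. In the first two lemmas, $S$ is an integral scheme,
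$\Gamma\subseteq\P^r_S$ is a closed subscheme, and $\beta\in H^i(\Gamma,\O_\Gamma)$.

\begin{lem}\label{cartier}
Let $D\subset S$ be an effective Cartier divisor, and let $\G$ be a coherent sheaf
on $\Gamma\times_SD$ which is flat over $D$. Regarded as a sheaf on $\Gamma$, it
satisfies $t(\G)=0$.
\end{lem}

\begin{proof}
We use the deformation to the normal cone. Let $M$ be the blow-up of $\P^1_S$
along $D\times\{\infty\}$. The center is defined locally by a regular sequence of
length two, so pullback gives
$$
H^i(S,\O_S)\cong H^i(\P^1_S,\O)\cong H^i(M,\O_M).
$$
Consequently all sections of $M\to S$ induce the same map
$H^i(M,\O_M)\to H^i(S,\O_S)$.

The strict transform $\widetilde D$ of $\P^1_D$ is an effective Cartier divisor on
$M$, isomorphic to $\P^1_D$. Let $\widetilde\G$ be the pullback of $\G$ to
$\Gamma\times_S\widetilde D$, regarded as a sheaf on $\Gamma\times_SM$. It is flat
over $\widetilde D$, and so has Tor-dimension at most one over $M$.

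The strict transforms of $S\times\{0\}$ and $S\times\{\infty\}$ are sections $j_0$
and $j_\infty$ of $M\to S$. Near $j_0$ the sheaf $\widetilde\G$ is the constant
family with fiber $\G$, while $j_\infty$ is disjoint from $\widetilde D$. By
Lemma \ref{trace} (2),
$$
t(\G)=j_0^*\,t(\widetilde\G)=j_\infty^*\,t(\widetilde\G)=0.\qedhere
$$
\end{proof}

\begin{lem}\label{torsion}
Let $\F$ be a coherent sheaf on $\Gamma$, of Tor-dimension at most one over $S$,
which vanishes on the generic fiber. Then there is a modification $h:S'\to S$ with
$h^*t(\F)=0$.
\end{lem}

\begin{proof}
Locally, $\F$ is the cokernel of an injective map of $S$--flat modules. This map
stays injective after pullback by any modification, since its source stays
torsion-free and nothing changes at the generic point. Hence the hypotheses on
$\F$ are preserved by modifications, and $t(\F)$ is compatible with them by
Lemma \ref{trace} (2).

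Choose $b$ and $e$ such that every fiber $\F_s$ is a quotient of
$\O(-b)^{\oplus e}$. All the sheaves that arise below have this property. By Lemma
\ref{wellorder}, we may use induction on the largest Hilbert polynomial $P$ of a
fiber, with $S$ allowed to vary. If $P=0$, then $\F=0$. Otherwise the closed
subscheme $S_P$ misses the generic point of $S$. Its formation commutes with base
change, so after blowing it up we may assume that it is an effective Cartier
divisor $D$.

Let $\G=\O_S(-D)\cdot\F\subseteq\F$. The quotient $\F/\G$ is flat over $D$, and
hence has Tor-dimension at most one over $S$. The same is therefore true of $\G$.
By Lemmas \ref{trace} (1) and \ref{cartier}, we have $t(\F)=t(\G)$. It remains to
show that every fiber of $\G$ has Hilbert polynomial less than $P$.

For $s\notin D$ we have $\G_s=\F_s$, and the assertion is clear. Suppose $s\in D$.
Replace $S$ by the spectrum of its local ring $(A,\m)$ at $s$, and let $a\in\m$
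define $D$. Multiplication by $a$ gives a surjection
$$
\F_s=\F/\m\F\longrightarrow a\F/a\m\F=\G_s.
$$
If $\G_s$ has Hilbert polynomial $P$, this map is an isomorphism. Now the ideal
$J=aA/a\m$ of $A/a\m$ has square zero, and is isomorphic to $A/\m$. For
$\overline\F=\F/a\m\F$, the displayed map is
$J\otimes\overline\F\to J\overline\F$. Since $\F/a\F$ is flat over $A/aA$, the
local criterion for flatness, \cite[Theorem 22.3]{Mat}, shows that $\overline\F$
is flat over $A/a\m$. Its Hilbert polynomial is $P$, so $\Spec A/a\m$ maps into
$S_P=D$. This says that $a\in a\m$, which is impossible as $a\ne0$.
\end{proof}

\begin{prop}\label{homotopy}
Let $W$ be a projective scheme over a ring $B$, and let $\beta\in H^i(W,\O_W)$. Let
$S$ be an integral $B$--scheme with function field $L'$, and let
$\gamma:\P^1_{L'}\to W$ be a $B$--morphism. Then there is a modification $S'\to S$
such that $\gamma(0)$ and $\gamma(\infty)$ extend to morphisms
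$e_0,e_\infty:S'\to W$, and
$$
e_0^*\beta=e_\infty^*\beta\quad\text{in }H^i(S',\O_{S'}).
$$
\end{prop}

\begin{proof}
Let $\Gamma$ be the closure of the graph of $\gamma$ in $\P^1_S\times_BW$. It is
integral and projective over $S$, with generic fiber $\P^1_{L'}$. After modifying
$S$ and taking the strict transform of $\Gamma$, we may assume that $\Gamma$ is
flat over $S$, by \cite[Th\'eor\`eme 5.2.2]{RG}. We may also assume that the points
$0$ and $\infty$ of the generic fiber extend to sections $s_0$ and $s_\infty$.
Their projections to $W$ are the morphisms $e_0$ and $e_\infty$. We form traces
using the pullback of $\beta$ to $\Gamma$.

Let $\sigma:\Gamma\to\P^1_S$ be the projection. For $a\in\{0,\infty\}$, let
$\Gamma_a=\sigma^{-1}(a)$. There are exact sequences
\begin{gather*}
0\to\sigma^*\O(-1)\to\O_\Gamma\to\O_{\Gamma_a}\to0,\\
0\to\F_a\to\O_{\Gamma_a}\to s_{a*}\O_S\to0,
\end{gather*}
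the second of which defines $\F_a$. They show that $\O_{\Gamma_a}$ and $\F_a$ have
Tor-dimension at most one over $S$. By Lemma \ref{trace} (1) and (3),
$$
e_0^*\beta+t(\F_0)=t(\O_\Gamma)-t(\sigma^*\O(-1))=e_\infty^*\beta+t(\F_\infty).
$$
The sheaves $\F_a$ vanish on the generic fiber. By Lemma \ref{torsion}, both
classes $t(\F_a)$ vanish on a common modification of $S$.
\end{proof}

\section{Polynomial curves and Hilbert series}

We next produce the curves to which Proposition \ref{homotopy} will be applied. In
this section $L$ and $\kappa$ are arbitrary fields, not necessarily of the same
characteristic. Later they will be the fraction field and the residue field of a
local domain.

\begin{lem}\label{index}
Let $Z_0$ be a projective scheme over $L$, carrying a coherent sheaf whose Euler
characteristic is nonzero in $\kappa$. Then $Z_0$ has an integral closed subscheme
$Z$ such that $\chi(\O_{Z'})$ is nonzero in $\kappa$ for every modification
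$Z'\to Z$.
\end{lem}

\begin{proof}
The Grothendieck group of coherent sheaves supported on a closed subset is
generated by the structure sheaves of its integral closed subschemes. Hence there
is an integral closed subscheme $Z$ with $\chi(\O_Z)\ne0$ in $\kappa$, and we
choose a minimal one. Then $\chi$ vanishes in $\kappa$ on all coherent sheaves
supported on proper closed subsets of $Z$. For a modification $h:Z'\to Z$, the
cohomology sheaves of the cone of $\O_Z\to Rh_*\O_{Z'}$ are of this kind. So
$\chi(\O_{Z'})=\chi(\O_Z)$ in $\kappa$.
\end{proof}

\begin{prop}\label{curves}
Give the variables of $L[x_1,\dots,x_n]$ positive integer weights
$w_1,\dots,w_n$. Let $f_1,\dots,f_c$ be polynomials of weighted degrees at most
$d_1,\dots,d_c$, where the $d_l$ are nonnegative integers with
$\sum d_l<\sum w_i$. Let $y\in L^n$ be a common zero of the $f_l$. Then there is an
integral projective $L$--scheme $Z$, with function field $L'$, such that:
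\begin{enumerate}
\item $\chi(\O_{Z'})$ is nonzero in $\kappa$ for every modification $Z'\to Z$;
\item there is a nonconstant $\gamma\in L'[\sigma]^n$ with $\gamma(0)=y$ and
$f_l(\gamma)=0$ for all $l$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m$ be a positive integer, to be chosen below. Let $T$ be the polynomial ring
over $L$ in variables $a_{ij}$ of degree $j$, where $1\le i\le n$ and
$1\le j\le mw_i$. Substituting $x_i=y_i+\sum_ja_{ij}\tau^j$ in $f_l$ gives an
expression
$$
\sum_{j=1}^{md_l}F_{lj}\,\tau^j,\qquad F_{lj}\in[T]_j.
$$
Let $M_r$ be the homology modules of the graded Koszul complex on the elements
$F_{lj}$. They are finitely generated graded modules over $T/(F_{lj})$, and the
alternating sum of their Hilbert series is
$$
H(z)=\sum_Nh_Nz^N=
\frac{\prod_{l=1}^c\prod_{j=1}^{md_l}(1-z^j)}
     {\prod_{i=1}^n\prod_{j=1}^{mw_i}(1-z^j)}.
$$

We claim that $m$ can be chosen so that the image of $H(z)$ in $\kappa(z)$ has a
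pole at $z=1$. If $\kappa$ has characteristic zero, any $m$ will do. Suppose it has
characteristic $p$. Then $1-z^j$ vanishes at $1$ to order $p^{v(j)}$, where $v$ is
the $p$--adic valuation. Put $\nu(N)=\sum_{j=1}^Np^{v(j)}$, and take $m=p^e$. Among
the integers $j\le mN$, the multiples of $m$ contribute $m\nu(N)$ to $\nu(mN)$. For
each $k<e$, those with $v(j)=k$ contribute $(1-1/p)mN$. Therefore
$$
\nu(mN)=m\bigl(\nu(N)+e(1-1/p)N\bigr),
$$
and the order of the pole of $H(z)$ at $1$ is
$$
m\Bigl(\sum_i\nu(w_i)-\sum_l\nu(d_l)
+e(1-1/p)\bigl(\sum_iw_i-\sum_ld_l\bigr)\Bigr).
$$
This is positive for $e\gg0$, which proves the claim.

With this choice of $m$, the integer $h_N$ is nonzero in $\kappa$ for infinitely
many $N$. Let $Z_0=\Proj T/(F_{lj})$. For $N\gg0$, the local cohomology modules of
$M_r$ at the irrelevant ideal vanish in degree $N$, so
$$
h_N=\sum_r(-1)^r\chi\bigl(Z_0,\widetilde{M_r(N)}\bigr).
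$$
Hence Lemma \ref{index} applies, and gives $Z\subseteq Z_0$ satisfying (1).

Write $Z=\Proj Q$, where $Q$ is a graded domain which is a quotient of
$T/(F_{lj})$. Inverting the nonzero homogeneous elements of $Q$ gives
$L'[u,u^{-1}]$, with $u$ of some degree $\delta>0$. The image of $a_{ij}$ in this
ring is zero unless $\delta$ divides $j$, in which case it is $b_{ij}u^{j/\delta}$
with $b_{ij}\in L'$. Set
$$
\gamma_i(\sigma)=y_i+\sum_{\delta\mid j}b_{ij}\,\sigma^{j/\delta}.
$$
The polynomials $f_l(\gamma)$ vanish, since they do so after the injective
substitution $\sigma=u\tau^\delta$. Some $b_{ij}$ is nonzero because $Z$ is
nonempty, and so (2) holds.
\end{proof}

\begin{rem}
The order of the pole modulo $p$ usually differs from its order in characteristic
zero. For a single equation of degree $p$ in $n$ variables of weight one, and
$m=1$, it is $n-(2p-1)$. Thus in the range $p<n<2p$, the computation gives nothing
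for lines, and we need curves of larger degree.
\end{rem}

\section{Isolated points of the non-rational locus}

We can now prove the main result. The case to keep in mind is that in which $B$ is
a field and the weights are one.

\begin{thm}\label{main}
Let $B$ be a ring, and give the variables of $T=B[x_1,\dots,x_n]$ positive integer
weights $w_1,\dots,w_n$. Let $f_1,\dots,f_c\in T$ have weighted degrees at most
$d_1,\dots,d_c$, where the $d_l$ are nonnegative integers with
$$
d_1+\dots+d_c<w_1+\dots+w_n.
$$
Let $\q$ be a minimal prime of $(f_1,\dots,f_c)$, and let $\p\supseteq\q$ be a prime
such that $\kappa(\p)$ is finite over $\kappa(\p\cap B)$. Set $R=(T/\q)_\p$. Let
$\pi:Y\to\Spec R$ be a resolution, with closed fiber $E$.
\begin{enumerate}
\item The map $H^i_E(Y,\O_Y)\to H^i(Y,\O_Y)$ is zero for all $i$.
\item Suppose that $f_1,\dots,f_c$ is a regular sequence in $T_\p$ generating
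$\q T_\p$, and that $N(\pi)$ does not meet the punctured spectrum of $R$. Then
$N(\pi)$ is empty.
\end{enumerate}
\end{thm}

\begin{proof}
We may localize $B$ at $\p\cap B$. Let $P=\Proj B[x_0,x_1,\dots,x_n]$, where $x_0$
has weight one, so that $\Spec T$ is the open set $x_0\ne0$. Then $\p$ is a closed
point $x$ of $P$. Let $\overline X$ be the closure of $\Spec T/\q$ in $P$. Embed $Y$
in some $\P^r_R$, and let $\overline Y$ be its closure in $\P^r_{\overline X}$. This
gives a projective modification $\overline\pi:\overline Y\to\overline X$ whose base
change to $\Spec R$ is $\pi$. Let $H\subset\overline Y$ be the inverse image of
$\{x_0=0\}$, with the reduced structure. Both assertions will follow from this one:

\medskip
\noindent$(*)$\quad\emph{If $\beta\in H^i(\overline Y,\O_{\overline Y})$ restricts
to zero on $H$, then it restricts to zero on $Y$.}
\medskip

Let $L$ and $\kappa$ be the fraction field and the residue field of $R$. Apply
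Proposition \ref{curves} to the point $y\in L^n$ given by the images of the $x_i$.
We obtain $Z$, $L'$, and a morphism $\gamma:\A^1_{L'}\to\Spec T/(f_1,\dots,f_c)$
taking $0$ to the point $\q$. Since $\q$ is a minimal prime, $\gamma$ takes the
generic point of $\A^1_{L'}$ to $\q$ as well. As $\overline\pi$ is birational and
$\overline Y$ is proper over $B$, it follows that $\gamma$ lifts to a morphism
$\P^1_{L'}\to\overline Y$. The point $\gamma(0)$ is the composition
$\Spec L'\to\Spec L\to\overline Y$. The point $\gamma(\infty)$ lies in $H$, because
one of the polynomials $\gamma_i$ is not constant.

Embed $Z$ in some $\P^s_L$, and let $S$ be its closure in $\P^s_Y$. Proposition
\ref{homotopy}, with $W=\overline Y$, gives a modification $S'\to S$ on which
$e_0^*\beta=e_\infty^*\beta$. Since $S'$ is integral, $e_0$ is the composition
$S'\to Y\to\overline Y$, and $e_\infty$ factors through $H$. Hence $\beta|_Y$
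pulls back to zero on $S'$. The generic fiber of $S'\to Y$ is a modification of
$Z$, so the Euler characteristic of its structure sheaf is a unit in $R$. Corollary
\ref{inject} now gives $\beta|_Y=0$, proving $(*)$.

(1) The set $E$ is the fiber of $\overline\pi$ over the closed point $x$, so
$H^i_E(Y,\O_Y)=H^i_E(\overline Y,\O_{\overline Y})$. The image in
$H^i(\overline Y,\O_{\overline Y})$ of a class in this group restricts to zero on
$H$, since $H$ is disjoint from $E$. Now apply $(*)$.

(2) Homogenize $f_l$ to a form of degree $d_l$. Shift the grading of the Koszul
complex on these forms by $-1$, and let $\mathcal J$ be the associated complex of
sheaves on $P$. Its terms are direct sums of sheaves $\O_P(-a)$ with
$$
1\le a\le1+\sum d_l<1+\sum w_i.
$$
These sheaves have no cohomology, by the usual \v Cech computation on a weighted
projective space. So $R\Gamma(P,\mathcal J)=0$.

Let $\mathcal I$ be the ideal sheaf of $H$ in $\overline Y$. Multiplication by $x_0$
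gives a map $\mathcal J\to\O_{\overline X}$ whose image vanishes along $x_0=0$, and
hence a morphism $\mathcal J\to R\overline\pi_*\mathcal I$. Let $\mathcal C$ be its
cone. Then
$$
H^i(\overline Y,\mathcal I)\cong H^i(P,\mathcal C)\quad\text{for all }i.
$$
At $x$, the complex $\mathcal J$ is a resolution of $R$. Thus $\mathcal C_x$ is the
cone of $R\to R\Gamma(Y,\O_Y)$, which by hypothesis is supported at the closed point
of $\Spec R$. If $\mathcal C_x\ne0$, then $x$ is an isolated point of the support of
$\mathcal C$. In any case $\mathcal C_x$ is a direct summand of
$R\Gamma(P,\mathcal C)$. The composition
$$
H^i(\overline Y,\mathcal I)\to H^i(Y,\O_Y)\to H^i(\mathcal C_x)
$$
is therefore surjective. Its first map is zero by $(*)$, and so $\mathcal C_x=0$.
\end{proof}

\begin{rem}
Part (1) has a form which does not mention resolutions. Let $Y\to\Spec R$ be any
projective modification. Then every class in the image of
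$H^i_E(Y,\O_Y)\to H^i(Y,\O_Y)$ vanishes on some modification $Y'$ of $Y$. Indeed,
the regularity of $Y$ was used only to apply Corollary \ref{inject}. In its place,
choose $Y'$ so that the strict transform of $S'$ is flat over $Y'$, and apply Lemma
\ref{trace} (4).
\end{rem}

\begin{ex}
The inequality in the theorem cannot be weakened. Let $V\subset\P^{n-1}$ be a smooth
complete intersection of positive dimension whose degrees add up to $n$. The blow-up
$Y$ of the vertex resolves the affine cone over $V$, and $H^{\dim V}(Y,\O_Y)$ has the
nonzero direct summand $H^{\dim V}(V,\O_V)$.
\end{ex}

\begin{ex}
Let $K$ be a field of characteristic $p$, and let $d$ be an integer prime to $p$ with
$p<d<n$. Consider
$$
f=x_1^d+\dots+x_n^d+g,
$$
where $g\in(x_1^p,\dots,x_n^p)$ is any polynomial of degree less than $d$. The
hypersurface $f=0$ is smooth at infinity, so it is normal with isolated
singularities. These are rational by Theorems \ref{known} (1) and \ref{main}. On the
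other hand $f^{p-1}\in(x_1^p,\dots,x_n^p)$, and so by Fedder's criterion, \cite{Fe},
the hypersurface is not F--pure at the origin.
\end{ex}

\begin{ex}
Weights are useful for inseparable covers. Let $h\in K[x_1,\dots,x_n]$ have degree
$D>0$, where $n\ge2$. Give the $x_i$ weight $p$, and a new variable $z$ weight $D$.
The theorem shows that if $(p-1)D<pn$, then every isolated singular point of
$z^p=h$ is rational.

For an example in mixed characteristic, take $B=\mathbb Z_p$, and let
$f\in\mathbb Z_p[x_1,\dots,x_n]$ be nonzero of degree less than $n$, with $n\ge2$.
If the local ring of $f=0$ at a closed point of the special fiber is regular on its
punctured spectrum, then it has rational singularities.
\end{ex}

\section{The codimension of the non-rational locus}

To treat points which are not closed, we move some of the variables into the
coefficient ring. From now on, all weights are equal to one.

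\begin{lem}\label{reduce}
Let $\p$ be a prime of $T=B[x_1,\dots,x_n]$, and let $e$ be the transcendence degree
of $\kappa(\p)$ over $\kappa(\p\cap B)$. If $d_1+\dots+d_c<n-e$, then the conclusions
of Theorem \ref{main} hold at $\p$, without the hypothesis that $e=0$.
\end{lem}

\begin{proof}
Renumber the variables so that the images of $x_1,\dots,x_e$ form a transcendence
basis. Apply the theorem with coefficient ring $B[x_1,\dots,x_e]$ and the remaining
$n-e$ variables.
\end{proof}

\begin{cor}\label{codim}
Let $X$ be a closed subvariety of $\A^n$ or $\P^n$ over any field, and let
$\pi:Y\to X$ be a resolution. Let $z$ be the generic point of a component of
$N(\pi)$. If $X$ is defined near $z$ by a regular sequence of polynomials of degrees
$d_1,\dots,d_c$, then $z$ has codimension at most $d_1+\dots+d_c$ in the ambient
space.

In particular, a complete intersection whose singular locus has codimension greater
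than $d_1+\dots+d_c$ in the ambient space has rational singularities, and
$R^i\pi_*\omega_Y=0$ for all $i>0$.
\end{cor}

\begin{proof}
We may work in an affine chart containing $z$. The non-rational locus meets
$\Spec\O_{X,z}$ exactly in its closed point. If $z$ had larger codimension, Lemma
\ref{reduce} and Theorem \ref{main} (2) would give $z\notin N(\pi)$. The last
assertion follows using Theorem \ref{known} (1) and (2).
\end{proof}

Recall that the \emph{strength} of a form $f$ is the largest integer $k$ such that $f$
lies in no ideal generated by $k$ forms of smaller positive degree. Linear forms have
infinite strength.

\begin{cor}
Given $c$ and $d$, there is an integer $A$ with the following property. Let
$f_1,\dots,f_c$ be linearly independent forms of positive degrees at most $d$, in any
number of variables, over an algebraically closed field of any characteristic. If
every nonzero form in their linear span has strength at least $A$, then they define a
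variety with rational singularities.
\end{cor}

\begin{proof}
By \cite[Theorem A]{AH}, for each $\eta$ there is an $A$, depending only on $c$, $d$,
and $\eta$, such that the hypothesis forces $f_1,\dots,f_c$ to be a regular sequence
whose quotient ring is regular in codimension $\eta$. Take $\eta=cd$. The quotient is
then a graded normal ring, hence a domain, and Corollary \ref{codim} applies.
\end{proof}

The first part of Theorem \ref{main} gives a similar bound for varieties which need
not be complete intersections.

\begin{cor}\label{frat}
Let $X$ be a subvariety of codimension $c$ in $\A^n$ or $\P^n$, which is an
irreducible component of the zero set of $c$ polynomials of degrees $d_1,\dots,d_c$.
Suppose that $X$ is F--rational, or else that it is Cohen--Macaulay and of klt type.
Then for every resolution $\pi$, each component of $N(\pi)$ has codimension at most
$\sum(d_l-1)$ in $X$.
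\end{cor}

\begin{proof}
Let $z$ be the generic point of a component of larger codimension, and put
$R=\O_{X,z}$. Let $Y\to\Spec R$ be the induced resolution, with closed fiber $E$. By
Theorem \ref{known} (3) and (4), we have $R\Gamma(Y,\O_Y)\cong R\oplus C$, where $C$
is nonzero and supported at the closed point. Since $C$ is unchanged by taking local
cohomology at that point, the summand $H^i(C)$ of $H^i(Y,\O_Y)$ lies in the image of
$H^i_E(Y,\O_Y)$. This image is zero by Lemma \ref{reduce} and Theorem \ref{main} (1).
So $C=0$, a contradiction.
\end{proof}

\begin{cor}
Let $X$ be as in Corollary \ref{frat}, Cohen--Macaulay and of klt type, and suppose
that $\sum(d_l-1)\le3$. Then $X$ has rational singularities and satisfies
Grauert--Riemenschneider vanishing. This applies, in every dimension and
characteristic, to canonical hypersurfaces of degree at most four, and to strongly
F--regular varieties of codimension at most three whose ideal is generated by
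quadrics.
\end{cor}

\begin{proof}
A component of $N(\pi)$ would have codimension at most three by Corollary
\ref{frat}, and at least four by Theorem \ref{known} (4). For the last assertion,
strongly F--regular varieties are Cohen--Macaulay and of klt type, see \cite{BKR}.
Moreover, among the generators of a prime ideal of height $c$ in a polynomial ring,
there are $c$ which generate it at its generic point.
\end{proof}

\section{Lipman's vanishing conjecture}

Let $A$ be a regular local ring, and $I$ a nonzero ideal. Lipman conjectured in
\cite{Li} that
$$
H^i(W,\omega_W\otimes I\O_W)=0\quad\text{for }i>0
$$
whenever $W\to\Spec A$ is a composition of blow-ups along regular centers for which
$I\O_W$ is invertible. Ishizuka and Yoshikawa proved this when the centers are closed
points, and gave counterexamples with $\dim A=4$ in every positive characteristic,
\cite{IY}. The following result places no restriction on the centers.

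\begin{thm}
Let $A$ be a local ring of $K[x_1,\dots,x_n]$, where $K$ is any field. Let $I$ be a
nonzero proper ideal of $A$, generated by polynomials of degree at most $d$, where
$d<\height I$. If $W\to\Spec A$ is a resolution such that $I\O_W$ is invertible, then
$H^i(W,\omega_W\otimes I\O_W)=0$ for all $i>0$.
\end{thm}

\begin{proof}
Let $f_1,\dots,f_r$ be the given generators, and set
$$
X=\Spec A[s_1,\dots,s_r]/(s_1f_1+\dots+s_rf_r).
$$
Since $\height I\ge2$, the $f_l$ have no common factor, and $X$ is integral. Let
$\mathcal E$ be the kernel of the surjection $\O_W^{\oplus r}\to I\O_W$, and let
$\rho:Y\to W$ be its total space. Then $Y$ is a regular closed subscheme of $\A^r_W$,
and the induced map $\pi:Y\to X$ is a resolution.

Over the complement of $V(I)$, the scheme $X$ is a vector bundle, and so is regular.
Hence a generic point $z$ of $N(\pi)$ would lie over a point of $V(I)$. Take
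$B=K[s_1,\dots,s_r]$ as the coefficient ring. The field $\kappa(z)$ is generated over
the residue field of its image in $\Spec B$ by the images of the $x_i$, so it has
transcendence degree at most $n-\height I<n-d$ over that field. The equation of $X$
has degree at most $d$ in the $x_i$. Lemma \ref{reduce} and Theorem \ref{main} (2) now
give $z\notin N(\pi)$. Thus $N(\pi)$ is empty, and $H^i(Y,\omega_Y)=0$ for $i>0$ by
Theorem \ref{known} (2).

Finally $\det\mathcal E^{\vee}\cong I\O_W$, so
$\omega_Y\cong\rho^*(\omega_W\otimes I\O_W)$. As $\rho$ is affine and $\O_W$ is a
direct summand of $\rho_*\O_Y$, the group $H^i(W,\omega_W\otimes I\O_W)$ is a direct
summand of $H^i(Y,\omega_Y)$.
\end{proof}

\begin{ex}
Let $A$ be the localization of $K[x_1,\dots,x_n]$ at $\m=(x_1,\dots,x_n)$, with
$n\ge2$. A proper ideal containing $\m^{n-1}$ has height $n$, and is generated by
polynomials of degree at most $n-1$. Hence Lipman's conjecture holds for all such
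ideals.
\end{ex}

\end{document}
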